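\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\hr}{hr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
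\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Higgs fields, Shafarevich dimension and incompressibility]
{$p$-adic Higgs fields, Shafarevich dimension, and incompressibility of \'etale covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety whose fundamental group has a generically large linear representation. We prove that, for every prime $p$, some finite \'etale cover of $X$ is $p$-incompressible. More generally, the essential dimension at $p$ of \'etale covers reaches the Shafarevich dimension of any complex local system. The proof compares the $p$-adic and complex Simpson correspondences to produce $\Z_p$-local systems whose Higgs fields have the largest possible rank. When $X$ carries a large semisimple local system, it also gives a $p$-adic analytic tower of covers with perfectoid residue fields, in which all mod $p$ cohomology above the middle degree dies.
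\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Brosnan and Fakhruddin \cite{BF} deduce the $p$-incompressibility of many congruence covers from their local monodromy at infinity. On a projective variety there is no such monodromy. The known results in that case use the special geometry of abelian varieties and Shimura varieties. We show here that a hypothesis on the fundamental group is enough: a smooth projective variety with a generically large local system has a $p$-incompressible \'etale cover for every prime $p$ (Theorem~\ref{t.ed}). The local system need not be integral, semisimple or of geometric origin. The same method extends the vanishing of completed cohomology above the middle degree from compact Shimura varieties to a suitable tower over any projective manifold with a large semisimple local system (Theorem~\ref{t.large}).

\subsection{Essential dimension and Shafarevich dimension}

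Let $X'\to X$ be a finite \'etale cover of a complex variety. Its \emph{essential dimension} is the least transcendence degree over $\C$ of a subfield of $\C(X)$ to which the generic fibre descends. Its \emph{essential dimension at $p$}, written $\ed(X'\to X;p)$, is the least value obtained after first passing to a finite extension of $\C(X)$ of degree prime to $p$. The cover is \emph{$p$-incompressible} if this number is $\dim X$. If $L$ is a $\Z_p$-local system on $X$, we write $X_{L,n}\to X$ for the smallest connected Galois cover on which $L/p^n$ is constant.

Now let $X$ be smooth and projective, and let $V$ be a complex local system on $X$. Consider the surjective morphisms with connected fibres from smooth projective birational models of $X$ to varieties $Y$, such that $V$ has finite monodromy on a general fibre. The least possible value of $\dim Y$ is the \emph{Shafarevich dimension} $\sd(V)$. It is the dimension of the Shafarevich variety of Campana and Koll\'ar \cite{Cam,Kol}, and it is unchanged by pullback to a finite \'etale cover. One calls $V$ \emph{generically large} if $\sd(V)=\dim X$, and \emph{large} if its pullback under every nonconstant morphism from a smooth projective variety has infinite monodromy.

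\subsection{Incompressibility results}

\begin{theorem}\label{t.ed}
Let $V$ be a complex local system on a smooth complex projective variety $X$, and let $p$ be any prime. Then there is a $\Z_p$-local system $L$ on $X$ such that
\[
\ed(X_{L,n}\to X;p)\geq \sd(V)\qquad\text{for all sufficiently large } n.
\]
In particular, if $V$ is generically large, then $X$ has a $p$-incompressible finite \'etale Galois cover.
\end{theorem}

The covers attached to $V$ itself do not suffice, even when $V$ is defined over $\Z$. For instance, a surjection from the fundamental group of a simple abelian variety onto $\Z$ defines a generically large unipotent local system. The corresponding covers are cyclic, so they have essential dimension at most one.

To say how $L$ is chosen, identify $\C$ with $\C_p$. The $p$-adic Simpson correspondence attaches to $L$ a Higgs bundle $(E,\theta)$ on $X$. We call the generic rank of $\theta\colon T_X\to\End E$ the \emph{Higgs rank} $\hr(L)$. It is also the rank of the geometric Sen map of \cite{Pan,RC}. Theorem~\ref{t.crit} shows that $\hr(L)$ bounds $\ed(X_{L,n}\to X;p)$ from below for large $n$. Most of the paper is devoted to the following existence theorem.

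\begin{theorem}\label{t.higgs}
For $X$, $V$ and $p$ as in Theorem~\ref{t.ed}, there is a $\Z_p$-local system $L$ on $X$ with $\hr(L)\geq\sd(V)$.
\end{theorem}

This is sharp. A Higgs field vanishes along any subvariety with finite monodromy, so $\hr(L)\leq\sd(L\otimes\C)$. Thus the largest Higgs rank of a $\Z_p$-local system on $X$ equals the largest Shafarevich dimension of a complex one. In particular, it is independent of $p$.

For a large semisimple local system we can treat all subvarieties at once.

\begin{theorem}\label{t.large}
Suppose that the smooth complex projective variety $X$ carries a large semisimple complex local system. For every prime $p$ there is a $\Z_p$-local system $L$ on $X$ with the following properties.
\begin{enumerate}
\item For each subvariety $Z\subset X$, the restriction of $X_{L,n}\to X$ to $Z$ is $p$-incompressible for all sufficiently large $n$.
\item The completed residue fields of the $p$-adic analytic tower $\varprojlim_n X_{L,n}$ are perfectoid.
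\item $\varinjlim_n H^i(X_{L,n},\Z/p^k)=0$ for all $i>\dim X$ and all $k\geq1$.
\end{enumerate}
\end{theorem}

Under the same hypothesis, Eyssidieux \cite{Eys} proved that the universal cover of $X$ is Stein, so that it has no cohomology above degree $\dim X$. Theorem~\ref{t.large} is a counterpart of this case of the Shafarevich conjecture for towers of finite covers.

\subsection{Contents of the paper}

Section~\ref{s.simpson} recalls the two Simpson correspondences and shows that they can be composed. Section~\ref{s.ed} proves that the Higgs rank bounds the essential dimension at $p$.

The rest of the paper studies the common kernel $\cF$ of the $p$-adic Higgs fields of all $\Z_p$-local systems on $X$. We restrict to a subvariety $Z$ on which $\cF$ has no nonconstant rational first integral, and must show that the monodromy on $Z$ is finite. Section~\ref{s.first} proves a criterion for the existence of first integrals, Proposition~\ref{p.bound}. Together with an argument in rank one, it implies that the semisimple $p$-adic local systems of a given rank on $X$ have only finitely many restrictions to $Z$. Section~\ref{s.indep} shows that the number of restrictions does not depend on $p$, and is the same for complex local systems. The composite of the two Simpson correspondences then permutes this finite set. Hence the complex Higgs fields also vanish on $\cF$, and finiteness of the monodromy follows. This argument, and the proofs of the main theorems, occupy Section~\ref{s.main}.

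\subsection{Comparison with earlier work}

Farb, Kisin and Wolfson \cite{FKW21} introduced wild ramification as a source of lower bounds for congruence covers of Shimura varieties of Hodge type, and Fakhruddin and Saini \cite{FS} extended their method. In \cite{FKW24}, prismatic cohomology is used to treat, for large $p$, varieties of maximal Albanese dimension and certain locally symmetric varieties of every type. The last step of Theorem~\ref{t.crit}, which detects essential dimension by a characteristic class at the generic point, follows \cite{FKW24}. Koll\'ar and Zhuang \cite{KZ} proved that multiplication by any $n\geq2$ on an abelian variety is incompressible. These papers concern specified covers of special varieties. Our theorem applies to far more varieties and to all primes, but it does not give an explicit cover.

For Shimura varieties, perfectoidness at infinite level and the resulting vanishing theorem originate with Scholze \cite{Sch15}. He \cite{He} proved the analogues of Theorem~\ref{t.large}(2),(3) for all Shimura varieties, using the computation of their Sen maps by Pan and Rodr\'iguez Camargo. We use He's criteria. What is new here is the existence of local systems with injective Sen map when no motivic description is available.

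Several ideas in the proof come from elsewhere. The division into local systems that move and local systems that do not is standard in work on the Shafarevich conjecture \cite{Eys,EKPR}. Counting arguments that turn an injective correspondence into a bijective one, and that derive integrality from companions, are due to Esnault and Groechenig \cite{EG18,EG20}. Section~\ref{s.indep} is a relative version of an argument of de Jong and Esnault \cite{dJE}. The use of the $\C^\times$-action in rank one follows Simpson \cite{Sim93}. The infinitesimal stabilizer in Proposition~\ref{p.bound} is modelled on proofs of Ax--Schanuel theorems such as \cite{MPT}.

\subsection{The conjectures of Brosnan and Fakhruddin}

Let $\mathbb H$ be a torsion-free polarizable integral variation of Hodge structure on a smooth variety $B$, with period image of dimension $d$. It is conjectured in \cite[\S1.5]{BF} that $\ed(\mathbb H/p^n\to B;p)\geq d$ whenever $p^n$ is large. A second conjecture \cite[\S5.1]{BF} predicts that every locally symmetric variety has a $p$-incompressible cover defined by a normal subgroup of finite index.

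\begin{corollary}\label{c.bf}
Let $p$ be any prime.
\begin{enumerate}
\item If $B$ is projective, there is a $\Z_p$-local system $L$ on $B$, having $\mathbb H\otimes\Z_p$ as a direct summand, such that $\ed(L/p^n\to B;p)\geq d$ for all sufficiently large $n$.
\item If $\Gamma$ is a cocompact lattice, arithmetic or not, in the automorphism group of a Hermitian symmetric domain $D$, then $\Delta\backslash D\to\Gamma\backslash D$ is $p$-incompressible for some normal subgroup $\Delta$ of finite index.
\end{enumerate}
\end{corollary}

Part (2) contains the second conjecture in the compact case. Part (1) is weaker than the first conjecture, which we do not prove: the base is projective, a summand is added to $\mathbb H$, and the bound on $n$ depends on $p$.

\subsection{General notation and conventions}

Varieties are irreducible. The letters $X$ and $Z$ denote smooth complex projective varieties unless we say otherwise, and $\pi_1$ is the topological fundamental group. Algebraic groups are written in boldface. We fix a prime $p$, a field isomorphism $\C\cong\C_p$ under which the variety $X$ of the theorems is defined over $\Qb_p$, and a generator of $\Z_p(1)$.

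A local system has complex coefficients unless others are specified. It is \emph{bounded} if its monodromy preserves an $\cO_{\C_p}$-lattice, and \emph{$p$-adic} if its monodromy is conjugate into $\GL_r(\Zb_p)$. Since $\pi_1(X)$ is finitely generated, bounded local systems are the same as continuous $\C_p$-representations of $\pi_1^{\mathrm{et}}(X)$, and their images have open pro-$p$ subgroups. Every $p$-adic local system is a direct summand of $L\otimes\C$ for some $\Z_p$-local system $L$. We write $M(X,r)$ for the affine moduli scheme of semisimple local systems of rank $r$.

\section{The two Simpson correspondences}\label{s.simpson}

\subsection{The complex correspondence}\label{ss.complex}

The facts in this subsection are due to Corlette and Simpson \cite{Cor,Sim92,Sim94}. Semisimple local systems $V$ on $X$ are equivalent to polystable Higgs bundles $(E,\theta)$ with vanishing rational Chern classes. The equivalence respects sums, duals and pullbacks; in particular, pullback preserves semisimplicity. Scaling $\theta$ defines a continuous action of $\C^\times$ on $M(X,r)(\C)$ which commutes with pullback.

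The bundle $E$ has a harmonic metric, with Chern connection $\partial+\bar\partial$, and the flat connection of $V$ is $\partial+\bar\partial+\theta+\theta^*$. In a flat frame on the universal cover, the metric is an equivariant real analytic map $u$ to the space $\Herm(V)$ of positive definite Hermitian forms. Identifying real tangent vectors with vectors of type $(1,0)$, we have
\begin{equation}\label{e.du}
du(v)=0\iff\theta(v)\text{ is skew-Hermitian}.
\end{equation}

An $E$-valued $1$-form $\eta$ is \emph{harmonic} if it is killed by both $\bar\partial+\theta$ and $\partial+\theta^*$. Write $\eta=\beta+\alpha$, with $\beta$ of type $(1,0)$ and $\alpha$ of type $(0,1)$. The conditions are
\begin{equation}\label{e.harm}
\begin{gathered}
\partial\beta=\bar\partial\alpha=\theta\wedge\beta=\theta^*\wedge\alpha=0,\\
\bar\partial\beta+\theta\wedge\alpha=\partial\alpha+\theta^*\wedge\beta=0.
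\end{gathered}
\end{equation}
Harmonic forms are real analytic, and they are preserved by pullbacks and by morphisms of the Higgs bundles above. The space $\cH^1(E)$ of harmonic forms maps isomorphically to $H^1(X,V)$. It also maps isomorphically to the group of Higgs extensions of $(\cO,0)$ by $(E,\theta)$, the extension attached to $\eta$ being $E\oplus\cO$ with
\begin{equation}\label{e.ext}
\text{holomorphic structure }\begin{pmatrix}\bar\partial&\alpha\\0&\bar\partial\end{pmatrix}
\quad\text{and Higgs field }\begin{pmatrix}\theta&\beta\\0&0\end{pmatrix}.
\end{equation}

We will use two symmetries of \eqref{e.harm}. First, for $|t|=1$ the same metric is harmonic for $(E,t\theta)$, and $\eta_t:=t\beta+\alpha$ is a harmonic form for it. Second, let $*\colon E\to E^\vee$ be the antilinear map given by the metric. Then $\eta^\dagger:=\alpha^*-\beta^*$ is harmonic for the dual Higgs bundle, and its $(1,0)$-part is $\alpha^*$.

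\subsection{The \texorpdfstring{$p$}{p}-adic correspondence}\label{ss.padic}

Choose an exponential for $\C_p$ in the sense of \cite{Heu25}, and a ring section of $B_{\mathrm{dR}}^+/\xi^2\to\C_p$, not required to be continuous. Base change along this section lifts all varieties and all morphisms compatibly. Heuer's theorem \cite[Theorem~1.1]{Heu25}, which extends work of Faltings \cite{Fal}, then gives an exact tensor equivalence
\[
\cS\colon\{\text{pro-\'etale vector bundles on }X\}\longrightarrow\{\text{Higgs bundles on }X\}
\]
that commutes with pullback. It sends an algebraic vector bundle $M$ to $(M,0)$. By GAGA we regard Higgs bundles as algebraic, and hence as complex analytic objects.

For a bounded local system $L$, put $\cS(L):=\cS(L\otimes\widehat\cO)$. We call its Higgs field the \emph{$p$-adic Higgs field} of $L$. We need three further facts.

\subsubsection{Extensions}
By the primitive comparison theorem, $H^i(X,L)=H^i(X_{\text{pro\'et}},L\otimes\widehat\cO)$ for $i=0,1$; see \cite[Theorem~5.1]{Sch13} and \cite[Theorem~5.2]{Heu22}. So $L\mapsto\cS(L)$ is fully faithful, and it identifies $H^1(X,L)$ with the group of Higgs extensions of $(\cO,0)$ by $\cS(L)$.

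\subsubsection{Rank one}\label{sss.one}
The $p$-adic Higgs field of a bounded character $\chi$ is the image of $\log\chi$ under the Hodge--Tate surjection $H^1(X,\C_p)\to H^0(X,\Omega^1)$ \cite{Heu22}. Every Higgs line bundle with vanishing rational Chern class is of the form $\cS(\chi)$ \cite[Theorem~1.1]{Heu24}.

\subsubsection{The local description}\label{sss.local}
Let $x$ be a rank one point of the adic space of $X$ over $\C_p$. Let $K$ be its completed residue field, $G_K$ the absolute Galois group, and $C_K$ the completed algebraic closure. For $t\in K^\times$, let $c_t\colon G_K\to\Z_p$ be the Kummer character. The isomorphism $\Omega^1_X\cong R^1\nu_*\widehat\cO(1)$ of \cite[Proposition~3.23 and Lemma~3.24]{Sch13b} gives a $K$-linear map
\[
\kappa\colon\Omega^1_X\otimes K\longrightarrow H^1(G_K,C_K),\qquad d\log t\longmapsto c_t,
\]
compatible with \'etale localization.

\'Etale locally, $\cS$ is Faltings's local correspondence for a toric chart \cite[\S4]{Heu25}. At the point $x$ this says the following. Let $\rho\colon G_K\to\GL_r(\C_p)$ be the representation given by $L$. There are coordinates $t_1,\dots,t_m$ on an \'etale neighbourhood of $x$, a finite extension $K'/K$, and a matrix $A\in\GL_r(C_K)$ such that
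\begin{equation}\label{e.local}
\rho(g)\,g(A)=A\exp\Bigl(\sum_i c_{t_i}(g)\,\theta_i\Bigr)\qquad(g\in G_{K'}).
\end{equation}
Here $\sum\theta_i\,d\log t_i$ is the $p$-adic Higgs field at $x$, written in a basis over $K'$. The sign convention plays no role below.

\subsection{Composing the correspondences}

For curves, semistability of $\cS(L)$ goes back to \cite{Fal}. We include a proof of what we need in all dimensions.

\begin{proposition}\label{p.stable}
Let $L$ be a bounded local system on $X$ and put $(E,\theta)=\cS(L)$. Then the rational Chern classes of $E$ vanish. If $L$ is irreducible, then $(E,\theta)$ is stable.
\end{proposition}

\begin{proof}
Fix a prime $\ell\neq p$. Pro-\'etale line bundles are the same as $v$-line bundles, and $v$-cohomology with coefficients in $\Z/\ell^k$ is \'etale cohomology \cite[\S14]{Sch17}. So the Kummer sequence gives each pro-\'etale line bundle a class $c_1\in H^2(X,\Z/\ell^k(1))$. For a Higgs line bundle $(M,\omega)$, the class of $\cS^{-1}(M,\omega)$ is $c_1(M)$. Indeed, this holds for $\omega=0$, and $\omega\mapsto c_1(\cS^{-1}(\cO,\omega))$ is a homomorphism from a divisible group to a finite group.

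The endomorphisms $\theta(v)$ commute, so they are simultaneously triangular over a finite extension of $\C(X)$. Hence there is a generically finite surjection $Y\to X$, with $Y$ smooth and projective, such that $E_Y$ has a complete flag of Higgs subbundles. Let $(M_i,\omega_i)$ be the graded pieces. After a further finite \'etale cover, the monodromy of $L_Y$ is a pro-$p$ group.

Let $Y_\infty\to Y$ be the corresponding pro-\'etale cover. On $Y_\infty$ the bundle $L\otimes\widehat\cO$ is trivial, so applying $\cS^{-1}$ to the flag gives a map from $Y_\infty$ to a flag variety. The bundles $\cS^{-1}(M_i,\omega_i)$ are the pullbacks of the tautological line bundles. Therefore $\prod_i(1+c_1(M_i))=1$ in $H^*(Y_\infty,\Z/\ell^k)$. This ring is the direct limit of the cohomology rings of finite covers of $p$-power degree \cite[\S14]{Sch17}, so it contains $H^*(Y,\Z/\ell^k)$. Thus the $\ell$-adic Chern classes of $E_Y$ vanish, and so do the rational Chern classes of $E$.

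Suppose that $E'\subset E$ is a saturated Higgs subsheaf of nonnegative degree and of rank $k$, where $0<k<\rk E$. Restrict to a general ample complete intersection curve $Y$. Then $\pi_1(Y)\to\pi_1(X)$ is surjective, and $E'_Y$ is a subbundle of some degree $e\geq0$. Choose $y\in Y$. By \S\ref{sss.one}, $(\det E'_Y)(-ey)$ with its Higgs field is $\cS(\chi)$ for a character $\chi$. By full faithfulness, its map to $\bigwedge^kE_Y$ comes from an embedding $\chi\to\bigwedge^kL_Y$. Away from $y$, the line $\chi\otimes\widehat\cO$ is the determinant of the subbundle $\cS^{-1}(E'_Y)$. So $\chi$ is spanned by a decomposable vector, and $L$ has an invariant subspace of dimension $k$.
\end{proof}

For a semisimple bounded $L$, we may therefore let $\Phi(L)$ be the semisimple local system whose complex Higgs bundle is $\cS(L)$. We do not claim that $\Phi(L)$ is bounded. The preceding discussion gives:

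\begin{corollary}\label{c.phi}
The assignment $\Phi$ preserves ranks, commutes with pullback, and is injective on isomorphism classes. There are linear isomorphisms
\[
\phi\colon H^1(X,L)\xrightarrow{\ \sim\ }\cH^1(\cS(L)),
\]
natural in the semisimple bounded local system $L$ and compatible with pullback.\qed
\end{corollary}

\section{Essential dimension and the Higgs rank}\label{s.ed}

\subsection{Killing Kummer classes}

Keep the notation of \S\ref{sss.local}, and put $H=\ker\rho\subset G_K$. The next lemma is a pointwise form of a basic construction of geometric Sen theory; compare \cite{Pan,RC}.

\begin{lemma}\label{l.kummer}
Suppose that $\omega\in\Omega^1_X\otimes K$ annihilates the kernel of the $p$-adic Higgs field $T_X\otimes K\to\End(E\otimes K)$. Then $\kappa(\omega)$ restricts to zero in $H^1(H,C_K)$.
\end{lemma}

\begin{proof}
Restriction to an open subgroup is injective on this cohomology. So we may replace $H$ by $H\cap G_{K'}$, and we may enlarge $K'$. Let $\mathfrak a\subset M_r(K')$ be the span of the commuting matrices $\theta_i$, and let $\mathfrak b$ be a linear complement. Put $c(g)=\sum c_{t_i}(g)\theta_i\in\mathfrak a$. By \eqref{e.local}, we have $g(A)=A\exp c(g)$ for $g\in H$.

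The map $(b,z)\mapsto(1+b)\exp z$ is an analytic isomorphism, defined over $K'$, from a small ball about $0$ in $\mathfrak b\times\mathfrak a$ onto a neighbourhood of $1$. Enlarge $K'$ so that $c(H)$ lies in this ball, and so that $A_0^{-1}A$ lies in this neighbourhood for some $A_0\in\GL_r(K')$. Write $A_0^{-1}A=(1+b)\exp z$ with $b\in\mathfrak b\otimes C_K$ and $z\in\mathfrak a\otimes C_K$. Uniqueness of this expression gives $g(z)=z+c(g)$ for $g\in H$.

By hypothesis, $\omega=\sum\lambda(\theta_i)\,d\log t_i$ for a $K'$-linear form $\lambda$ on $\mathfrak a$. So the restriction of $\kappa(\omega)$ is $\lambda\circ c$, which is the coboundary of $\lambda(z)$.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{t.crit}
Let $L$ be a $\Z_p$-local system on $X$. For all sufficiently large $n$, the covers $X_{L,n}\to X$ and $L/p^n\to X$ have essential dimension at $p$ at least $\hr(L)$.
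\end{theorem}

\begin{proof}
Put $d=\hr(L)$ and $m=\dim X$. We may assume that $d>0$. The rigid space $X$ contains a polydisc as an open subspace, and hence an open affinoid with ring $\C_p\langle t_1^{\pm1},\dots,t_m^{\pm1}\rangle$. Let $x$ be its Gauss point. Then $K$ is the completion of $\C_p(t_1,\dots,t_m)$, and it contains $F:=\C(X)$. In particular, the Higgs field has rank $d$ at $x$.

Let $K_\infty$ be the completion of $K(t_i^{1/p^\infty}:1\leq i\leq m)$, with Galois group $\Z_p^m$. It is a perfectoid field, and $\cO_K$ is an equivariant direct summand of $\cO_{K_\infty}$. By almost purity, the kernel of
\begin{equation}\label{e.almost}
\textstyle\bigwedge^d(\cO_K/p^k)^m=H^d(\Z_p^m,\cO_K/p^k)\longrightarrow H^d(G_K,\cO_{C_K}/p^k)
\end{equation}
is killed by $p$, for every $k$.

Choose independent forms $\omega_1,\dots,\omega_d\in\bigoplus_i\cO_K\,d\log t_i$ that annihilate the kernel of the Higgs field. Regard $\kappa(\omega_j)$ as a homomorphism $G_K\to\cO_K$. By Lemma~\ref{l.kummer}, it agrees on $H$ with the coboundary of some $z_j\in C_K$. After scaling $\omega_j$ we may assume that $z_j\in\cO_{C_K}$. The cocycle
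\[
a_j(g)=\kappa(\omega_j)(g)-(g(z_j)-z_j)
\]
vanishes on $H$. So it is a cocycle on $G_K/H$ with values in $\cO_{C_K}^H$. By \eqref{e.almost}, the class of $a_1\cup\dots\cup a_d$ in $H^d(G_K,\cO_{C_K}/p^k)$ is nonzero for large $k$.

Modulo $p^k$ this cup product is a locally constant cocycle on $G_K/H$. Its values generate a finite $p$-primary submodule $M$. Let $G_n$ be the image of $G_K$ in the automorphism group of $L/p^n$. For all large $n$ we have thus found a class
\[
a\in H^d(G_n,M)\quad\text{with nonzero image in }H^d(G_K,M).
\]

Suppose that one of the two covers has essential dimension at $p$ less than $d$. Then, over an extension $F'/F$ of degree prime to $p$, it descends to a subfield $F_0\subset F'$ of transcendence degree less than $d$. Some field factor $K'$ of $F'\otimes_FK$ has degree prime to $p$ over $K$. The map $G_{K'}\to G_n$ factors through the image of $G_{K'}$ in $G_{F_0}$. That image is a closed subgroup of a group of cohomological dimension less than $d$. So $a$ maps to zero in $H^d(G_{K'},M)$. This contradicts the injectivity of restriction from $K$ to $K'$.
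\end{proof}

\section{A criterion for the existence of first integrals}\label{s.first}

This section uses only complex geometry.

\subsection{Transitive distributions}

\begin{definition}
A \emph{distribution} on $Z$ is a $\C(Z)$-subspace $\cF$ of the space of rational vector fields. A \emph{first integral} is a rational function killed by $\cF$. We call $\cF$ \emph{transitive} if all its first integrals are constant.
\end{definition}

We also view $\cF$ as a subbundle of $T_Z$ over a dense Zariski open set. The first integrals form a subfield that is algebraically closed in $\C(Z)$. It follows, by considering minimal polynomials, that the pullback of a transitive distribution to a finite cover is transitive.

\begin{remark}\label{r.fibration}
After blowing up $Z$, the field of first integrals defines a morphism $Z\to Y$ with connected fibres. The distribution $\cF$ is tangent to the fibres, so $\dim Y\leq\operatorname{codim}\cF$. Its restriction to a very general fibre is transitive. To see this, descend everything to a countable algebraically closed field $k$. A very general fibre is the base change of the generic fibre along an embedding $k(Y)\to\C$, and formation of the field of constants of a set of derivations commutes with such a base change.
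\end{remark}

\begin{lemma}\label{l.compact}
Let $\cF$ be a transitive distribution on $Z$, let $Z'\to Z$ be a connected covering space, and let $f$ be a nonconstant real analytic map from $Z'$ to a real analytic manifold. Suppose that $\ker df$ is a complex subspace at each point, and that it contains $\cF$. Then the points of $Z'$ lying on compact fibres of $f$ form a set of measure zero.
\end{lemma}

\begin{proof}
Choose a basis of $\cF$ that is regular on an affine open set $Z^0$. Let $a_1,\dots,a_N\in\cO(Z^0)$ be linearly independent over $\C$. We claim that $\det(D_ia_j)\neq0$ for some words $D_1,\dots,D_N$ in the basis vector fields, the empty word being allowed. Otherwise there is a nonzero relation $\sum c_jDa_j=0$, with $c_j\in\C(Z)$, valid for all words $D$. Take a shortest one, with some $c_j=1$. Differentiating it shows that all the $c_j$ are first integrals. They are therefore constant, which is absurd.

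Apply this to the initial segments of a countable basis of $\cO(Z^0)$. Outside a set of measure zero, none of the resulting determinants vanishes. Any germ of complex submanifold through such a point, to which $\cF$ is tangent, is Zariski dense in $Z$.

Let $m>0$ be the maximal rank of $df$. The image of the locus where the rank is smaller is a countable union of submanifolds of dimension less than $m$. Its preimage has measure zero. Off this preimage, the fibres of $f$ are complex submanifolds of positive codimension to which $\cF$ is tangent. If such a fibre is compact, its image in $Z$ is a proper algebraic subset, by the theorems of Remmert and Chow. The lemma follows.
\end{proof}

\begin{corollary}\label{c.discrete}
Let $V$ be a semisimple local system on $Z$ with discrete monodromy group $\Gamma$. Suppose that its complex Higgs field is nilpotent and vanishes on a transitive distribution. Then $\Gamma$ is finite.
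\end{corollary}

\begin{proof}
Let $Z'\to Z$ be the cover with group $\Gamma$. The harmonic metric $u\colon Z'\to\Herm(V)$ is proper, since $\Gamma$ acts properly on the target and cocompactly on the source. A nilpotent skew-Hermitian matrix is zero, so \eqref{e.du} gives $\ker du=\ker\theta$. By Lemma~\ref{l.compact}, $u$ is constant. Hence $Z'$ is compact.
\end{proof}

\subsection{Harmonic forms vanishing on a distribution}

Let $(E,\theta)$ be polystable with vanishing Chern classes, and let $\eta=\beta+\alpha\in\cH^1(E)$. We call the pair $(E,\eta)$ \emph{basic} for $\cF$ if
\[
\theta(v)=0,\qquad\beta(v)=0,\qquad\alpha(\bar v)=0\qquad\text{for all }v\in\cF.
\]

\begin{proposition}\label{p.bound}
Let $\cF$ be a transitive distribution on $Z$. Let $(E_j,\theta_j)$, $j\in J$, be pairwise nonisomorphic stable Higgs bundles with vanishing Chern classes. Suppose that each has a nonzero harmonic form $\eta_j=\beta_j+\alpha_j$ such that $(E_j,\eta_j)$ is basic for $\cF$. Then
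\[
\sum_{j\in J}\rk E_j\leq2\dim Z.
\]
In particular, $J$ is finite.
\end{proposition}

\begin{proof}
We may assume that $J$ is finite and nonempty. For $|s|=1$, let $V_j^s$ be the irreducible representation of $\pi_1(Z)$ attached to $(E_j,s\theta_j)$. Fix $t\neq1$ on the unit circle, so close to $1$ that $t\notin\R$ and $V_j^s\not\cong V_l^{s'}$ whenever $j\neq l$ and $s,s'\in\{1,t\}$.

On the universal cover $\widetilde Z$, the form $(\eta_j)_s$ has a primitive with values in $V_j^s$. These primitives and the harmonic metrics give a real analytic map
\[
f=f_J\colon\widetilde Z\longrightarrow N_J:=\prod_{j\in J}\ \prod_{s\in\{1,t\}}\Herm(V_j^s)\times V_j^s.
\]
It is equivariant for a homomorphism from $\pi_1(Z)$ to $\prod\GL(V_j^s)\ltimes V_j^s$, whose image we call $\Gamma$. By \eqref{e.du}, a vector $v$ lies in $\ker df$ exactly when $s\theta_j(v)$ is skew-Hermitian and $s\beta_j(v)+\alpha_j(\bar v)=0$ for all $j$ and both values of $s$. As $t\notin\R$, this means that $\theta_j(v)$, $\beta_j(v)$ and $\alpha_j(\bar v)$ all vanish. So $\ker df$ is a complex subspace containing $\cF$.

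Let $m=m_J>0$ be the maximal rank of $df$. We prove by induction on $|J|$ that $m_J\geq\sum_J\rk E_j$, starting from $m_\emptyset=0$. This suffices, since $m_J\leq2\dim Z$.

Let $\mathbf A$ be the real Zariski closure of $\Gamma$ and $\mathfrak a$ its Lie algebra. Each $\xi\in\mathfrak a$ gives a vector field on $N_J$. Put
\[
\mathfrak h=\{\xi\in\mathfrak a:\ \xi_{f(x)}\in\im df_x\text{ whenever }\rk df_x=m\}.
\]
This subspace is stable under $\Gamma$, so it is stable under $\mathbf A$ and is an ideal. The condition on $\xi$ says that the minors of size $m+1$ of $(df,\xi\circ f)$ vanish. By analyticity, it is enough to check it on a nonempty open set.

\smallskip
\emph{Step 1: $\mathfrak h\neq0$.}
Let $B\subset\widetilde Z$ be a finite union of closed coordinate balls whose translates cover $\widetilde Z$. Then $Q=f(B)$ is a compact subanalytic set of dimension $m$, and
\[
\Theta=\{a\in\mathbf A(\R):\ \dim(aQ\cap Q)=m\}
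\]
is definable in the o-minimal structure $\R_{\mathrm{an}}$.

Suppose that $\Theta$ is finite. Consider the sets $\gamma Q\cap\gamma'Q$ with $\gamma,\gamma'\in\Gamma$ and $\gamma^{-1}\gamma'\notin\Theta$. There are countably many, each of dimension less than $m$, so their preimages under $f$ have measure zero. A point outside these sets lies in only finitely many translates $\gamma Q$. Hence, on the cover $Z'\to Z$ with group $\Gamma$, almost every point lies on a compact fibre of $f$. This contradicts Lemma~\ref{l.compact}.

So $\Theta$ is infinite, and it contains a definable $C^1$ arc $a\colon I\to\Theta$ with nowhere vanishing derivative. Let $Q^{\mathrm{reg}}$ be the set of points near which $Q$ is a $C^1$ manifold of dimension $m$. The definable set $\{(u,y)\in I\times Q:a(u)y\in Q\}$ has dimension $m+1$. It therefore contains a product $I'\times Q'$, where $I'$ is an interval and $Q'\subset Q^{\mathrm{reg}}$ is open and nonempty. Fix $u_0\in I'$, and shrink $Q'$ so that $Q''=a(u_0)Q'$ is open in $Q^{\mathrm{reg}}$. The nonzero element $\xi=a'(u_0)a(u_0)^{-1}$ of $\mathfrak a$ is then tangent to $Q$ along $Q''$. The set $B\cap f^{-1}(Q'')$ contains a nonempty open subset of $\widetilde Z$ on which $\rk df=m$, and there $\im df$ is the tangent space of $Q$. Thus $\xi\in\mathfrak h$.

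\smallskip
\emph{Step 2: $\mathfrak h$ contains a nonzero translation.}
Let $V=\bigoplus V_j^s$ be the space of translations, and put $U=\mathfrak a\cap V$. The group $\mathbf A/U$ acts faithfully and semisimply on $V$, so it is reductive. If $U$ projected to zero in some $V_j^s$, the affine action on $V_j^s$ would factor through $\mathbf A/U$ and would have a fixed point. The nonzero harmonic form $(\eta_j)_s$ would then be exact, which is impossible. So the projection of $U$ is nonzero, and by irreducibility it spans $V_j^s$ over $\C$.

Suppose that $\mathfrak h\cap V=0$. Then $[\mathfrak h,U]\subset\mathfrak h\cap U=0$, so the linear part of any element of $\mathfrak h$ kills $U$. This linear part is complex linear and preserves each $V_j^s$, so it is zero. Hence $\mathfrak h\subset V$ and $\mathfrak h=0$, contrary to Step~1.

\smallskip
\emph{Step 3: the induction.}
Put $U'=\mathfrak h\cap V$. Let $J_0\neq\emptyset$ be the set of $j$ such that $U'$ has nonzero projection to $V_j^{s}$ for some $s=s(j)$. The representations $V_j^{s(j)}$, $j\in J_0$, are pairwise nonisomorphic irreducible quotients of $U'\otimes_\R\C$. Hence $\dim_\R U'\geq\sum_{J_0}\rk E_j$. At a general point, $U'$ is contained in $\im df_J$, and it is killed by the projection $N_J\to N_{J\smallsetminus J_0}$. Therefore
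\[
m_J\geq\dim_\R U'+m_{J\smallsetminus J_0}\geq\sum_{j\in J}\rk E_j.\qedhere
\]
\end{proof}

\section{Independence of the prime}\label{s.indep}

Fix a morphism $g\colon Z\to X$ and a rank $r$. Let $\Sigma$ be the set of isomorphism classes of the local systems $g^*\tau$, where $\tau$ is semisimple of rank $r$ on $X$. Let $\Sigma_p\subset\Sigma$ be the subset obtained from $p$-adic $\tau$. In this section $p$ and the embedding $\Qb_p\subset\C$ are arbitrary.

\begin{proposition}\label{p.indep}
If $\Sigma$ has at least $N$ elements, for an integer $N$, then so does $\Sigma_p$. Hence, if either set is finite, then $\Sigma_p=\Sigma$.
\end{proposition}

We use two results on sheaves over finite fields.

\begin{enumerate}[(a)]
\item Let $\mathcal M$ be the reduced moduli scheme, over a ring of cyclotomic integers, of absolutely irreducible representations of $\pi_1(X)$ with given rank and given determinant of finite order. Let $z$ be a closed point of its smooth locus, of sufficiently large residue characteristic $\ell$. Spread out $X$ over a finitely generated ring, and let $X_s$ be a smooth closed fibre whose characteristic is sufficiently large in terms of $z$. After a finite extension of the residue field of $s$, there is a lisse $\Zb_\ell$-sheaf on $X_s$, with determinant of finite order, whose pullback under specialization reduces to $z$. This is the lifting step in the proof of weak integrality in \cite{dJE}. It follows Drinfeld \cite{Dri01} and uses Gaitsgory's proof of de Jong's conjecture \cite{Gai}.

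\item An irreducible lisse $\Qb_\ell$-sheaf on $X_s$ with determinant of finite order is pure of weight zero. If $p$ is not the characteristic, then for any isomorphism $\Qb_\ell\cong\Qb_p$ it has a companion, that is, a lisse $\Qb_p$-sheaf with the same characteristic polynomials of Frobenius \cite{Laf,Dri12}.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{p.indep}]
Choose $\tau_1,\dots,\tau_N$ with distinct pullbacks, and decompose $\tau_i=\bigoplus_j\tau_{ij}$ into irreducibles. The condition that these $N$ sums have distinct trace functions on $\pi_1(Z)$ is Zariski open in the tuple $(\tau_{ij})$. Torsion points are Zariski dense in the character group of $\pi_1(X)$. So, after twisting the $\tau_{ij}$ by characters, we may assume that they have determinants of finite order.

Let $\mathcal M_{ij}$ be the corresponding moduli schemes in (a), over a common base. In their product, consider the open set where each coordinate lies in the smooth locus and the $N$ trace functions on $\pi_1(Z)$ are distinct. Its generic fibre is nonempty, so it has a closed point $(z_{ij})$ of large residue characteristic $\ell$. Spread out $g$, and choose a closed fibre $g_s\colon Z_s\to X_s$ of large characteristic different from $p$, with $Z_s$ and $X_s$ smooth and geometrically connected. By (a), the $z_{ij}$ lift to sheaves $\cL_{ij}$ on $X_s$. The sums $\cL_i=\bigoplus_j\cL_{ij}\otimes\Qb_\ell$ have pairwise nonisomorphic pullbacks to the geometric fibre $Z_{\bar s}$, since their traces already differ modulo $\ell$.

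Let $\cL_i'$ be the companion of $\cL_i$ given by (b). Lisse sheaves $\mathcal A,\mathcal B$ on $Z_s$ that are pure of weight zero are geometrically semisimple. Moreover, $\dim\Hom_{Z_{\bar s}}(\mathcal A,\mathcal B)$ is the number of poles of absolute value one, with multiplicity, of the $L$-function of $\mathcal A^\vee\otimes\mathcal B$ \cite{Del80}. These dimensions detect geometric isomorphism, and they are unchanged on passing to companions. So the $\cL'_i$ also have distinct pullbacks to $Z_{\bar s}$. The specialization maps for $X$ and $Z$ are surjective and compatible with $g$. Pulling back the $\cL'_i$ to $X$ therefore gives $N$ distinct elements of $\Sigma_p$.
\end{proof}

\section{Local systems of maximal Higgs rank}\label{s.main}

\subsection{The kernel of the \texorpdfstring{$p$}{p}-adic Higgs fields}\label{ss.kernel}

Throughout this subsection, $g\colon Z\to X$ is a morphism and $\cF$ is a \emph{transitive} distribution on $Z$ such that
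\begin{equation}\label{e.hyp}
\begin{gathered}
\text{for every $p$-adic local system $L$ on $X$,}\\
\text{the $p$-adic Higgs field of $g^*L$ vanishes on $\cF$.}
\end{gathered}
\end{equation}
Both conditions persist on finite \'etale covers of $Z$.

\begin{lemma}\label{l.basic}
Let $L$ be a semisimple $p$-adic local system on $X$, and let $L_1$ be a quotient of $g^*L$. If $e\in H^1(Z,L_1)$ is the image of a class in $H^1(X,L)$, then $(\cS(L_1),\phi(e))$ is basic for $\cF$.
\end{lemma}

\begin{proof}
By the naturality in Corollary~\ref{c.phi}, it is enough to show that $(g^*\cS(L),g^*\eta)$ is basic for every $\eta=\beta+\alpha\in\cH^1(\cS(L))$. The Higgs field vanishes on $\cF$ by \eqref{e.hyp}. The space $H^1(X,L)$ is spanned by classes defined over $\Zb_p$, and the corresponding extensions of $\C$ by $L$ are $p$-adic local systems. By \eqref{e.hyp} and \eqref{e.ext}, the form $g^*\beta$ vanishes on $\cF$ for these classes, and hence for every $\eta$. Applying this to $L^\vee$ and $\eta^\dagger$ gives the condition on $\alpha$.
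\end{proof}

\begin{lemma}\label{l.alg}
Let $\tau$ be a semisimple $p$-adic local system on $X$. Then all traces of $g^*\tau$ are algebraic numbers.
\end{lemma}

\begin{proof}
It is equivalent to show that all eigenvalues are algebraic. So we may pass to a finite cover of $Z$ and assume that the Zariski closure $\mathbf G$ of $\tau(\pi_1(Z))$ is connected. It is reductive. The roots and the characters of $\mathbf G$ generate a subgroup of finite index in the character group of a maximal torus. It therefore suffices to rule out the following two cases.

\smallskip
\emph{Case 1: some $\gamma_0\in\pi_1(Z)$ has transcendental trace $\lambda$ on a simple ideal $\mathfrak s$ of $\mathfrak g=\operatorname{Lie}\mathbf G$.}
Choose a basis in which $\mathbf G$ is defined over $\Qb$, and a derivation $\delta$ of $\C$ with $\delta\lambda\neq0$. Then $\xi(\gamma)=\delta(\tau(\gamma))\tau(\gamma)^{-1}$ is a cocycle on $\pi_1(X)$ with values in $\End\tau$. On $\pi_1(Z)$ it takes values in $\mathfrak g$. Its component $\xi_{\mathfrak s}$ in $\mathfrak s$ satisfies
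\[
\delta\lambda=\tr_{\mathfrak s}\bigl(\ad\xi_{\mathfrak s}(\gamma_0)\circ\Ad\tau(\gamma_0)\bigr).
\]
The right side vanishes for coboundaries, so $\xi_{\mathfrak s}$ is not a coboundary. Extend the projection $\mathfrak g\to\mathfrak s$ to a $\mathbf G$-equivariant map $\End\tau\to\mathfrak s$. We have found an irreducible quotient $\mathfrak s$ of $g^*\End\tau$ for which the map
\[
H^1(X,\End\tau)\longrightarrow H^1(Z,\mathfrak s)
\]
is nonzero. For any automorphism $\sigma$ of $\C$, applied to the coefficients, the same holds for $\tau^\sigma$ and $\mathfrak s^\sigma$.

In a suitable basis, $\tau$ is defined over a finitely generated ring $R\subset\Zb_p$ containing $\lambda$. Complete $\lambda$ to a transcendence basis of the fraction field of $R$. Perturb $\lambda$ slightly in $\Zb_p$, keeping the basis algebraically independent. By continuity of roots, we obtain embeddings $\sigma\colon R\to\Zb_p$ with infinitely many different values $\sigma(\lambda)$. Extend them to automorphisms of $\C$. The $\tau^\sigma$ are $p$-adic, and the $\mathfrak s^\sigma$ lie in infinitely many isomorphism classes. So the stable Higgs bundles $\cS(\mathfrak s^\sigma)$ also lie in infinitely many classes. By Lemma~\ref{l.basic}, each has a nonzero harmonic form making it a basic pair. This contradicts Proposition~\ref{p.bound}.

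\smallskip
\emph{Case 2: some character $\chi$ of $\mathbf G$ takes a transcendental value on $\pi_1(Z)$.}
The local system $\chi$ is a summand of $g^*T(\tau)$ for some tensor construction $T$. Let
\[
I\subset M(X,r)\times M(Z,1)
\]
be the closed subset of pairs $(\tau',\chi')$ such that $\chi'$ is a summand of $g^*T(\tau')$. Let $I_0$ be an irreducible component containing $(\tau,\chi)$. It is defined over $\Qb$, so its projection to $M(Z,1)$ is not constant. The group $\C^\times$ acts on $I(\C)$ by homeomorphisms. Homeomorphisms of complex analytic sets permute their irreducible components \cite[Lemma~A8]{GL}. Since $\C^\times$ is divisible, it preserves $I_0$.

Let $\mathbf T\subset M(Z,1)$ be the subgroup generated by the ratios of characters in the image of $I_0$. It is a subtorus of positive dimension, and taking products of ratios gives a surjective morphism $I_0^{2k}\to\mathbf T$ for some $k$. Write $\operatorname{Lie}\mathbf T=W\otimes\C$ with $W\subset H^1(Z,\Q)$. The action of $\C^\times$ on
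\[
M(Z,1)(\C)=H^1(Z,S^1)\times H^1(Z,\R)
\]
is trivial on the first factor, and is scalar multiplication on $H^1(Z,\R)\cong H^0(Z,\Omega^1)$. It preserves $\mathbf T$, so $W$ is a sub-Hodge structure. Hence $W=a^*H^1(A,\Q)$ for a nonconstant morphism $a\colon Z\to A$ to an abelian variety.

The points of $I_0(\Qb_p)$ for which $\tau'$ is $p$-adic form a nonempty $p$-adically open set, which is therefore Zariski dense. At these points the $p$-adic Higgs field of $\chi'$ vanishes on $\cF$, by \eqref{e.hyp}. The bounded characters with this property form a group. Since $I_0^{2k}\to\mathbf T$ is generically smooth, this group contains a neighbourhood of $1$ in $\mathbf T(\Qb_p)$. By \S\ref{sss.one}, the Higgs fields of the characters in that neighbourhood span $a^*H^0(A,\Omega^1)$. Thus $da$ vanishes on $\cF$, which contradicts transitivity.
\end{proof}

\begin{proposition}\label{p.finite}
For every semisimple local system $V$ on $X$, the monodromy of $g^*V$ is finite.
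\end{proposition}

\begin{proof}
Let $r=\rk V$, and define $\Sigma$ and $\Sigma_p$ as in Section~\ref{s.indep}. Let $R$ be an irreducible component of $\Hom(\pi_1(X),\GL_r)$ that has a $\Zb_p$-point. Such points form a $p$-adically open set, so one of them is a smooth point of $R$. By the Baire category theorem over a finite extension of $\Q_p$, there is a nearby $\Zb_p$-point that is generic in $R$ over $\Qb$. Apply Lemma~\ref{l.alg} to its semisimplification. It follows that the trace of each element of $\pi_1(Z)$ is constant on $R$. There are finitely many components, so $\Sigma_p$ is finite. By Proposition~\ref{p.indep},
\[
\Sigma=\Sigma_p\quad\text{is finite.}
\]

For $p$-adic $\tau$ we have $\Phi(g^*\tau)=g^*\Phi(\tau)$, and $\Phi(\tau)$ is semisimple of rank $r$. So $\Phi$ maps $\Sigma=\Sigma_p$ injectively to $\Sigma$, and is therefore a permutation of $\Sigma$. Thus the complex Higgs bundle of every member of $\Sigma$ is $\cS(g^*\tau)$ for some $p$-adic $\tau$. By \eqref{e.hyp}, its Higgs field vanishes on $\cF$. The divisible group $\C^\times$ acts trivially on the finite set $\Sigma$, so these Higgs fields are also nilpotent.

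Let $U$ be the direct sum of the members of $\Sigma$. Since $\Sigma$ is stable under automorphisms of the coefficient field, $U$ has rational traces. Proposition~\ref{p.indep} gives $\Sigma=\Sigma_{p'}$ for every prime $p'$, so these traces are integers. The monodromy group $\Gamma$ of $U$ spans a semisimple algebra, on which the trace form is nondegenerate. If $\gamma_1,\dots,\gamma_k\in\Gamma$ form a basis of this algebra, the coordinates $x\mapsto\tr(x\gamma_i)$ embed $\Gamma$ in $\Z^k$. So $\Gamma$ is discrete, and it is finite by Corollary~\ref{c.discrete}. Finally, $g^*V$ is a summand of $U$.
\end{proof}

\begin{corollary}\label{c.ss}
Let $V$ be a semisimple local system on $X$ and let $h\colon Z\to X$ be any morphism. There is a $\Z_p$-local system $L$ on $X$ with $\hr(h^*L)\geq\sd(h^*V)$.
\end{corollary}

\begin{proof}
Choose $L$ with $\hr(h^*L)$ maximal, and let $\cF$ be the generic kernel of the $p$-adic Higgs field of $h^*L$. The kernel for a direct sum is the intersection of the kernels. So the pullback of every $p$-adic local system on $X$ has Higgs field vanishing on $\cF$. Let $S$ be a very general fibre of the map $Z\to Y$ of Remark~\ref{r.fibration}. Then $S\to X$ and $\cF|_S$ satisfy the hypotheses of this subsection. By Proposition~\ref{p.finite}, $V$ has finite monodromy on $S$. Hence
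\[
\sd(h^*V)\leq\dim Y\leq\operatorname{codim}\cF=\hr(h^*L).\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{t.ed} and \ref{t.higgs}}

\begin{proof}[Proof of Theorem~\ref{t.higgs}]
Let $q\colon X'\to X$ be finite \'etale. Any $\Z_p$-local system $L'$ on $X'$ is a summand of $q^*q_*L'$, so $\hr(q_*L')\geq\hr(L')$. We may therefore replace $X$ by a finite \'etale cover. By Selberg's lemma, we may assume that the semisimplification of $V$ has torsion-free monodromy.

Choose $L$ of maximal Higgs rank, and let $\cF$ be the generic kernel of its Higgs field. Blowing up changes neither $\pi_1(X)$ nor the invariants in question. So we may assume that the first integrals of $\cF$ define a morphism $f\colon X\to Y$. Let $S$ be a very general fibre. As in Corollary~\ref{c.ss}, the hypotheses of \S\ref{ss.kernel} hold for $S\to X$, and it suffices to show that $V$ has trivial monodromy on $S$.

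Let $\mathbf N$ be the Zariski closure of the monodromy of $V$ on $S$. It is unipotent, by Proposition~\ref{p.finite} and torsion-freeness. Suppose that it is nontrivial. Choose a smooth dense open set $Y^0\subset Y$ over which $f$ is smooth, and put $X^0=f^{-1}(Y^0)$. The map $\pi_1(X^0)\to\pi_1(X)$ is surjective, and the image of $\pi_1(S)$ in $\pi_1(X^0)$ is normal. So $\Hom(\mathbf N,\mathbf G_a)$ is a nonzero subspace of $H^1(S,\C)$ on which $\pi_1(X^0)$ acts through $\pi_1(X)$. Hence the subspace $W\subset H^1(S,\Q)$ fixed by the kernel of $\pi_1(X^0)\to\pi_1(X)$ is nonzero.

The monodromy representation on $H^1(S,\Q)$ is semisimple, and $W$ is a sum of isotypic components. It is therefore a sub-Hodge structure \cite[\S4.2]{Del71}. Write $W=a^*H^1(A,\Q)$, with $a\colon S\to A$ a nonconstant morphism to an abelian variety.

By construction, $W$ is the fibre of a semisimple local system $\mathbb W$ on $X$ that is constant on $S$. It has a $\Z$-lattice, so it is $p$-adic. It is of geometric origin, since over $X^0$ it is a summand of $f^*R^1f_*\Q$. The inclusion $W\subset H^1(S,\Q)$ is a global section of $R^1f_*\mathbb W^\vee$ over $Y^0$. By the global invariant cycle theorem \cite[Corollaire~6.2.8]{BBD}, this section comes from a class in $H^1(X,\mathbb W^\vee)$. Every element of $W\otimes\C$ is the image of this class under a morphism $\mathbb W^\vee_\C|_S\to\C$. By Lemma~\ref{l.basic}, the forms in $\phi(W\otimes\C)$ vanish on $\cF$.

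Since $\phi$ commutes with pullback by $a$ and is an isomorphism on $A$, the space $\phi(W\otimes\C)$ contains $a^*H^0(A,\Omega^1)$. So $da$ vanishes on the transitive distribution $\cF|_S$, a contradiction.
\end{proof}

Theorem~\ref{t.ed} follows from Theorems~\ref{t.higgs} and~\ref{t.crit}.

\begin{proof}[Proof of Corollary~\ref{c.bf}]
By the theorem of the fixed part, the period map is constant on a smooth subvariety with finite monodromy. So $\sd(\mathbb H\otimes\C)\geq d$. Add $\mathbb H\otimes\Z_p$ to the local system given by Theorem~\ref{t.higgs}. This does not decrease the Higgs rank, so Theorem~\ref{t.crit} gives (1).

For (2), choose a torsion-free subgroup $\Gamma'\subset\Gamma$ of finite index, contained in the identity component of the automorphism group. The adjoint representation of $\Gamma'$ is faithful. It is large because $D$ has no compact subvariety of positive dimension. Theorem~\ref{t.ed} gives a subgroup of finite index in $\Gamma'$ defining a $p$-incompressible Galois cover of $\Gamma'\backslash D$. Let $\Delta$ be its normal core in $\Gamma$. The result follows, since essential dimension at $p$ cannot increase on passing to a subgroup or a quotient of the Galois group.
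\end{proof}

\subsection{Large local systems}

We use two theorems of He.

\begin{enumerate}[(a)]
\item Let $F$ be a henselian valued field of rank one containing $\Qb_p$, with a finite transcendence basis $t_1,\dots,t_e$ over $\Qb_p$. If the Kummer classes $c_{t_i}$ vanish in $H^1(G_F,C_F)$, then the completion of $F$ is perfectoid. This is \cite[Theorem~1.8]{He}: the $c_{t_i}$ are the images of the $d\log t_i$ under the coboundary map of the Faltings extension, and the hypothesis there is equivalent to the vanishing of that map.

\item Let $Y$ be smooth and proper over $\Qb_p$, and let $\widetilde Y\to Y$ be pro-finite \'etale. Suppose that every residue field of $\widetilde Y$ has perfectoid completion for every rank one valuation extending that of $\Qb_p$. Then $H^i_{\mathrm{et}}(\widetilde Y,\Z/p^k)=0$ for $i>\dim Y$ and all $k$ \cite[Theorem~1.19]{He}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{t.large}]
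Let $V$ be large and semisimple. If $h\colon Z\to X$ is a resolution of a subvariety, then $\sd(h^*V)=\dim Z$. By Corollary~\ref{c.ss}, some $\Z_p$-local system on $X$ has Higgs field injective on the tangent spaces of a dense open subset of that subvariety. By noetherian induction and taking direct sums, we obtain a single $L$ and a finite partition of $X$ into smooth locally closed subvarieties $Z^0_j$, such that the Higgs field of $L$ is injective on every tangent space of every $Z_j^0$.

The generic point of any subvariety lies in some $Z_j^0$. So $L$ has full Higgs rank on a resolution of that subvariety, and Theorem~\ref{t.crit} gives (1).

Let $x$ be a rank one point of the adic space of $X$, with completed residue field $K$. Let $K_L/K$ be the extension cut out by $L$. The completed residue fields of the tower are the completions of the fields $K_L$. The point $x$ lies in some $Z^0_j$. Lemma~\ref{l.kummer}, applied to a smooth compactification of $Z_j^0$ that maps to $X$, shows that the entire image of $\kappa$ dies over $K_L$.

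Choose a transcendence basis $t_1,\dots,t_e$ over $\C_p$ of the residue field of the scheme $X$ at the support of $x$. The $t_i$ lift to units near $x$ in $Z_j^0$, so the classes $c_{t_i}$ die over $K_L$. Now $K$ is finite over the completion of $\Qb_p(t_1,\dots,t_e)$. By Krasner's lemma, there is a henselian algebraic extension $F$ of $\Qb_p(t_1,\dots,t_e)$ with the same completion and the same absolute Galois group as $K_L$. Statement (a) gives (2).

Finally, $X$ has a model over $\Qb_p$, to which all its finite \'etale covers descend. The completions of valued residue fields that occur in (b) are among the fields just considered. So (b), together with the comparison of \'etale and singular cohomology, gives (3).
\end{proof}

\end{document}
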